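# Universal deformation quantization is unique in dimension at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $n\ge4$. We prove that every star-product given by a universal formula in a Poisson bi-vector and a torsion-free connection is equivalent to Kontsevich's star-product, after a change of the parameter $\hbar$. This holds on all smooth affine algebraic, Stein, and real-analytic Poisson manifolds of dimension $n$, with no restriction on the singularities of the bracket. The formula has to work only in the given dimension, and it need not come from a formality morphism or from the graph complex. The proof shows that every universal flow on Poisson structures is a rescaling modulo Poisson coboundaries. Both statements fail for $n=2,3$.

## Introduction

How many essentially different ways are there to deform, or to quantize, all Poisson structures by a single formula? Kontsevich found a quantization formula [K2], as well as flows $\dot P=Q(P)$ built from graph cocycles [K1]. Bouisaghouane, Buring and Kiselev [BBK] verified explicitly that the tetrahedral flow preserves the Jacobi identity to first order. They also showed that no vector field made of Kontsevich graphs trivializes it. Composing a quantization formula with a flow gives another quantization formula, so the two questions are closely tied.

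Formulae which work in all dimensions and on graded manifolds are governed by the Grothendieck–Teichmüller group [Wi, D2, AM]. That classification does not cover formulae specific to one dimension. Nor does it say whether two formulae give different algebras on a given manifold. On this last question, Ammar, Chloup and Gutt [ACG] introduced universal star-products depending on a connection and proved their uniqueness up to order $\hbar^3$. Uniqueness to all orders is known for linear brackets, see [Gu, Proposition 9]. The tetrahedral flow is known to be trivial on Nambu-determinant brackets in low dimensions [JSK], and the existence of a nontrivial graph flow is listed as open in [JK].

We settle the question to all orders, for every universal formula and all algebraic or analytic brackets: in dimension $n\ge4$, the only freedom is to rescale.

Section 1 contains the statements. In section 2 we trivialize a flow where the rank of $P$ is constant; the trivializing fields are parametrized by a canonical torsor of Hamiltonians. In section 3 we extend this torsor across all singularities, and in section 4 we deduce the theorems. Appendix A contains a local computation, and Appendix B shows that the bound on $n$ is sharp.

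Several ideas come from elsewhere. Lemma 3 is the symbol argument familiar from the algebraic Poincaré lemma. The alternation of rescaling and reduction of dimension is modelled on Fefferman and Phong [FP]. Appendix A is close in spirit to the study of Poisson blow-ups in [Po, LMPZ]. Theorem 1 is a Poisson counterpart of the Anderson–Torre theorem on symmetries of the Einstein equations [AT].

## 1. The main problem: From universal formulae to equivalence classes

### 1.1. Universal formulae

All connections are torsion-free. We write $\partial_P=[\![P,\cdot]\!]$ for the Poisson differential and $H_f=\{f,\cdot\}$.

**Definition 1.** A *universal tensor* is a finite linear combination, with constant coefficients, of contractions of products of $P$, the curvature of a connection $\nabla$, and their covariant derivatives. A *universal polydifferential operator* is a finite sum of such tensors contracted with covariant derivatives of the arguments.

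A *universal flow in dimension $n$* is a universal bi-vector $Q$ such that $\partial_PQ(P,\nabla)=0$ for all holomorphic germs $(P,\nabla)$ on $\mathbb C^n$ with $P$ Poisson.

A *universal star-product in dimension $n$* is a series
$$f\star g=fg+\sum_{k\ge1}\hbar^kB_k(f,g)$$
which is associative for all such germs. Here the $B_k$ are universal operators vanishing on constants, and $B_1(f,g)-B_1(g,f)=\{f,g\}$.

This is wider than the definition in [ACG]: the dimension is fixed, all contractions are allowed, and no homogeneity in $P$ is assumed.

**Remark 1.** The points where $P$ has locally constant rank are dense. By the Darboux theorem, a differential identity therefore holds for all Poisson structures once it holds for constant ones in arbitrary coordinates. In particular, real smooth germs would give the same definition.

We call $(M,P,\nabla)$ *admissible* if $M$ is a smooth complex affine variety, a Stein manifold, or a real-analytic manifold, and $P,\nabla$ are respectively algebraic, holomorphic, or real-analytic. Vector fields and equivalences are taken in the same category. In the real case the formulae have real coefficients. Connections exist in all three cases.

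### 1.2. The Kontsevich star-product

We use the formality theorem [K2] in Dolgushev's covariant form [D1], whose universality is explained in [ACG]. It assigns to a formal Poisson structure $\Pi=P+O(\hbar)$ a star-product
$$f\star^K_\Pi g=fg+\tfrac{\hbar}{2}\Pi(df,dg)+\cdots,$$
whose $k$th term is $\hbar^k$ times a universal operator of degree $k$ in $\Pi$. The products $\star^K_\Pi$ and $\star^K_{\Pi'}$ are equivalent if and only if $\Pi'=\exp(L_Z)\Pi$ for a formal vector field $Z=O(\hbar)$. The construction uses only the connection and applies in each of the three categories.

### 1.3. Main result

**Theorem 1.** *Let $Q$ be a universal flow in dimension $n\ge4$. There is a constant $\kappa$ such that every admissible $(M,P,\nabla)$ of dimension $n$ carries a vector field $X$ with*
$$Q(P,\nabla)=\kappa P+[\![P,X]\!].$$
*Here $\kappa P$ is the part of $Q$ which is linear in $P$.*

**Theorem 2** (Main result). *Let $\star$ be a universal star-product in dimension $n\ge4$. There is a unique series $\nu\in1+\hbar\,\mathbb C[[\hbar]]$ such that $\star$ is equivalent to $\star^K_{\nu P}$ on every admissible $(M,P,\nabla)$ of dimension $n$.*

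## 2. Solution of the coboundary problem at regular points

### 2.1. Constant bi-vectors

Let $B$ be a commutative $\mathbb C$-algebra with commuting derivations $\partial_1,\dots,\partial_m$. Let $P$ be a Poisson bi-vector with entries in $B$, and let $E$ be a $B$-module with a compatible action of the $\partial_i$.

Denote by $E\{u\}$ the differential polynomials in finitely many free fields $u$ with coefficients in $E$, and by $E\{u\}^+$ those without constant term. The differential $\partial_P$ acts through total derivatives. Put $(P\xi)^i=\sum_jP^{ij}\xi_j$.

**Lemma 3.** *Suppose that the ideal generated by the $(P\xi)^i$ contains a regular sequence of length $e$ on $E[\xi]$. Then the complex $E\{u\}^+\otimes\bigwedge^\bullet\mathbb C^m$ is exact in degrees below $e$. One can take $e=2$ if some entry of $P$ is invertible.*

*Proof.* Consider the part of degree $k\ge1$ in $u$. Represent the derivatives of the $k$ factors by variables $\xi^{(1)},\dots,\xi^{(k)}$, and filter by the total number of derivatives, which we call the *order*. On highest-order parts, or *symbols*, $\partial_P$ acts as $P\xi\wedge{}$ with $\xi=\sum_l\xi^{(l)}$. The symbols are the $S_k$-invariants in a sum of copies of $E[\xi]$. So the graded complex is a direct summand of a sum of Koszul complexes, and these are exact in degrees below $e$.

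If $P^{12}$ is invertible, then $(P\xi)^1,(P\xi)^2$ can replace $\xi_2,\xi_1$ as variables, so they form a regular sequence. ∎

Fix $n\ge4$ and a universal flow $Q$. Its homogeneous parts are flows, so we assume that $Q$ has degree $d$ in $P$.

For constant $P$, the flow is a $GL_n$-equivariant polynomial in $P$ and the jets of the Christoffel symbols $\Gamma$. Give $\partial_I\Gamma$ the *weight* $|I|+1$. Counting indices shows that $Q$ has weight $2d-2$. Hence $Q=0$ if $d=0$, and $Q=\kappa P$ if $d=1$.

Let $d\ge2$, so that $Q$ vanishes at $\Gamma=0$. The equations $P\xi=0$ have codimension $n-1\ge3$ in the space of pairs $(P,\xi)$. Lemma 3 for the polynomial ring $B=\mathbb C[P^{ij}]$ gives
$$Q(P,\Gamma)=\partial_PX(P,\Gamma)\qquad(P\text{ constant}).\tag{1}$$
Since $GL_n$ is reductive, we can choose $X$ equivariant, of degree $d-1$ in $P$ and of weight $2d-3$.

If $d=2$, then $X$ is a multiple of $P^{ij}\Gamma^k_{jk}\partial_i=\nabla_jP^{ij}\partial_i$. By Remark 1, $Q$ is then always the coboundary of a multiple of $\operatorname{div}_\nabla P$. **From now on $d\ge3$.**

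We define $Q$ and $X$ in dimension $m\le n$ by substituting $P\oplus0$ and $\Gamma\oplus0$. Equivariance has two consequences.

First, scaling the second summand shows that
$$X(P\oplus P',\Gamma\oplus0)=X(P,\Gamma)\oplus0\qquad\text{for constant }P,P'.\tag{2}$$
By (1) and Remark 1, the same formula holds for $Q$, with any Poisson $P$.

Second, let $y$ be the leaf coordinates and $c$ the Casimirs of a constant $P$. Call $\Gamma$ *adapted* if $\Gamma^c_{yy}=\Gamma^c_{yc}=0$. Each jet of an adapted $\Gamma$ either carries only indices $y$, or has more lower than upper indices $c$. Scaling $c$ shows that $X(P,\Gamma)$ is then tangent to the leaves and is computed on each leaf separately.

### 2.2. Changes of Darboux coordinates

**Lemma 4.** *Consider polynomials in the jets of one or several flat symplectic connections on the standard $\mathbb C^{2r}$, $r\ge1$. A polynomial of positive weight with zero total differential vanishes. A closed $1$-form with such coefficients, of weight at least $2$, is the differential of such a polynomial.*

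*Proof.* A flat symplectic connection is obtained from the trivial one by a unique symplectomorphism tangent to the identity. The jets of these maps are the time-one flows of arbitrary Hamiltonians $h$ vanishing to third order, and $\Gamma_{ijk}=\pm\partial_{ijk}h+O(h^2)$. So our ring is freely generated by the symmetrized derivatives $\Gamma_I$, $|I|\ge3$, and $\partial_j\Gamma_I=\Gamma_{Ij}$ modulo products.

Filter by the number $k$ of factors; this filtration is finite in each weight. The graded pieces are direct summands of sums of Koszul complexes of $\xi_1,\dots,\xi_{2r}$ acting diagonally on $L^{\otimes k}$, where $L=(\xi)^3\subset\mathbb C[\xi]$. For $k\ge1$ these modules are torsion-free, so $H^0=0$. The module $\mathbb C[\xi]\otimes L^{\otimes(k-1)}$ is free, whence
$$H^1(L^{\otimes k})=H^0\bigl((\mathbb C[\xi]/L)\otimes L^{\otimes(k-1)}\bigr).$$
This vanishes for $k\ge2$ and lies in weight $1$ for $k=1$. ∎

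**Definition 2.** A *family* is a submersion $Y\to S$ of complex manifolds, with fibres of dimension $m\le n$, and a holomorphic Poisson bi-vector $P$ along the fibres. A *morphism* of families covers a generically submersive map of bases and is a local Poisson isomorphism on each fibre.

Charts, tensors and connections are always taken along the fibres. Let $Y^{\rm reg}$ be the set where the rank of $P$ is locally constant. Let $\mathcal A=\mathcal O_Y\{\Gamma\}$ be the sheaf of differential polynomials in an indeterminate connection $\nabla$, so that $Q$ is a bi-vector with coefficients in $\mathcal A$. In a chart with trivial connection $\nabla_0$ we put $F^+=F-F(\nabla_0)$.

**Proposition 5.** *On $Y^{\rm reg}$ there is an $\mathcal A$-torsor $\mathcal T$, with a map $\tau\mapsto X(\tau)$ to vector fields with coefficients in $\mathcal A$, such that*
$$\partial_PX(\tau)=Q,\qquad X(\tau+f)=X(\tau)+\partial_Pf.$$
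*It has the following properties.*

- **(T1)** *It is compatible with morphisms.*
- **(T2)** *Replacing $P$ by $\lambda P$, where $\lambda$ is a unit on $S$, multiplies the transition functions by $\lambda^{d-2}$ and $X$ by $\lambda^{d-1}$.*
- **(T3)** *On $\mathbb C^2\times N$ with $P=\partial_p\wedge\partial_q+P_N$, its value at a product connection $0\oplus\nabla_N$ is the pull-back of the value of $\mathcal T_N$ at $\nabla_N$.*

*Proof.* Locally there are flat connections $D$ with $DP=0$. Put $X_D=X(P,\nabla-D)$. We construct transition functions $f_{DD'}$. Where $P\equiv0$, they are zero by definition.

Suppose that $P\ne0$. The difference $D'-D$ is adapted and $Q(P,D')=0$. So $X_D(D')$ is, on each leaf, a symplectic vector field of weight $2d-3\ge3$. By Lemma 4 it equals $\partial_PF(D,D')$ for a unique polynomial $F$ of weight $2d-4$ in the leafwise jets.

The field $X_D-X_{D'}-X_D(D')$ is closed and vanishes at $\nabla=D'$. By Lemma 3 there is a unique $f_{DD'}\in\mathcal A$ with
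$$\partial_Pf_{DD'}=X_D-X_{D'},\qquad f_{DD'}(D')=F(D,D').$$
Applying that lemma over the ring generated by the jets of $D'-D$, we see that $f_{DD'}$ is a polynomial of weight $2d-4$ in the jets of $D'-D$ and $\nabla-D'$. Adapted connections again form a free field, so by uniqueness $f_{DD'}$ is computed leafwise on them.

The function $f_{DD'}+f_{D'D''}-f_{DD''}$ is closed, hence independent of $\nabla$ by Lemma 3. Its value at $\nabla=D''$ is a leafwise polynomial of positive weight with zero differential. It vanishes by Lemma 4.

We can therefore define $\mathcal T$ by local sections $\tau_D$ with $\tau_D-\tau_{D'}=f_{DD'}$ and $X(\tau_D)=X_D$. Properties (T1)–(T3) follow from (2) and the uniqueness of $F$ and $f_{DD'}$. If $P_N\equiv0$ in (T3), all product connections agree on the leaves, so the transition functions vanish, as required. ∎

### 2.3. Dependence on the connection

Let $R_m$ be the ring of differential polynomials in $P^{ij}$, $1\le i,j\le m$, modulo those which vanish on all Poisson germs. It is a domain. Indeed, by Remark 1 it suffices to test on $\varphi^*P_0$ with $P_0$ constant, and the finite jets of pairs $(\varphi,P_0)$ form an irreducible variety.

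**Lemma 6.** *For each entry $P^\alpha$ of $P$ there is a field $W_\alpha$ with coefficients in $R_m[1/P^\alpha]\{\Gamma\}^+$ such that $\partial_PW_\alpha=Q^+$. We have $W_\alpha-W_\beta=\partial_Pg_{\alpha\beta}$ for a unique cocycle $g_{\alpha\beta}\in R_m[1/P^\alpha P^\beta]\{\Gamma\}^+$.*

*For $m\le n-2$ there is also a field $W_*$ with coefficients in $R_m\{\Gamma\}^+$, of degree $d-1$ in $P$ and equivariant under diagonal matrices, such that*
$$W_{12}(\partial_1\wedge\partial_2\oplus P,\,0\oplus\Gamma)=0\oplus W_*(P,\Gamma),\qquad\partial_PW_*=Q^+.$$

*Proof.* Work over $R_n[1/P^{12}]$. Modulo $(P\xi)^1$ and $(P\xi)^2$, the form $(P\xi)^3$ has coefficients proportional to $(P\wedge P)^{123j}/P^{12}$. It is nonzero because $n\ge4$. As $R_n$ is a domain, the three forms are a regular sequence. Lemma 3 gives $W_{12}$, which we take homogeneous and equivariant under diagonal matrices.

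For $m<n$, substitute $P\oplus0$ and $\Gamma\oplus0$ and keep the first $m$ components. Permuting the coordinates gives the other $W_\alpha$, and Lemma 3 gives the $g_{\alpha\beta}$.

On a product, scale $x^1$ and $x^2$ independently. This shows that the first two components of $W_{12}$ vanish and that the others do not involve $P^{12}$. These define $W_*$. ∎

## 3. Extension across the singularities

Let $j\colon Y^{\rm reg}\to Y$ be the inclusion. An *extension* of $\mathcal T$ is a subsheaf $\mathcal E\subset j_*\mathcal T$ which is an $\mathcal A$-torsor and on which $X$ has holomorphic coefficients.

**Theorem 7.** *Every family has an extension $\mathcal E$, and these can be chosen so that the following hold.*

- **(E1)** *They are compatible with morphisms and with the rescalings in* (T2).
- **(E2)** *If $m\le n-2$, then $X(\tau)^+-W_*\in\partial_P\mathcal A^+$ for all germs $\tau\in\mathcal E$.*

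Condition (E2) does not depend on the chart. Indeed, for two charts on $Y$, Lemma 3 shows that the corresponding fields $W_{12}$ on $\mathbb C^2\times Y$ differ by an element of $\partial_P\mathcal A$ plus a field independent of $\nabla$. Restricting to product connections gives the same statement for $W_*$.

We prove the theorem by induction on $m$. If $P\equiv0$, and in particular if $m\le1$, take $\mathcal E=\mathcal T$. Otherwise let $\mathcal I\ne0$ be the ideal generated by the entries of $P$, and let $\Sigma$ be its zero set. We construct $\mathcal E$ on successively larger open sets, for all families of fibre dimension $m$ at once.

### 3.1. Points where $P\ne0$

Lemma 3 with $E=j_*\mathcal O/\mathcal O$ shows that at such points
$$f\in j_*\mathcal A,\quad\partial_Pf\text{ holomorphic}\quad\Longrightarrow\quad f^+\text{ holomorphic}.\tag{3}$$

Choose functions with $\{p,q\}=1$. They determine a Weinstein splitting $Y=\mathbb C^2\times N$, $P=\partial_p\wedge\partial_q+P_N$, see [We]. If $P_N\equiv0$, the point is regular and there is nothing to do.

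Otherwise choose a chart on $N$. By induction and (E2), $\mathcal E_N$ has a local section $\tau_N$ with $X(\tau_N)^+=W_*$. By (T3) and Lemma 3, there is a unique section $\tau$ of $\mathcal T$ with
$$\tau(\nabla_0)=\tau_N(\nabla_0),\qquad X(\tau)^+=W_{12}.$$
The field $X(\tau)$ is holomorphic. We put $\mathcal E=\tau+\mathcal A$.

On product connections, $\tau$ and $\tau_N$ have the same field $X$, and they agree at $\nabla_0$. By Lemma 3 on $N^{\rm reg}$, they agree at all product connections. So by (3), $\mathcal E$ consists of the sections with holomorphic $X$ whose value at one, and then at every, product connection lies in the pull-back of $\mathcal E_N$. Thus $\mathcal E$ depends at most on $(p,q)$.

We claim that $\mathcal E$ is invariant under Hamiltonian isotopies, which act on $\mathcal T$ by (T1). The derivative $L_h\tau$ of $\tau$ along $H_h$ is a linear differential operator in $h$ with coefficients in $j_*\mathcal A$, because the $f_{DD'}$ are polynomial in jets. Moreover, $\partial_P(L_h\tau)=L_hX(\tau)$ is holomorphic. Lemma 3, with free field $h$ and $E=j_*\mathcal A/\mathcal A$, shows that $L_h\tau$ is holomorphic. Integrating along the isotopy proves the claim.

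Any two pairs $(p,q)$ vanishing at the given point are related by such an isotopy. To see this, join them by a path of pairs $(p_t,u_t)$ which vanish at the point and have nonzero bracket there. This is possible in the complex line through the two pairs. Solve $\{p_t,q_t\}=1$ with $q_t=0$ on $u_t=0$. The equations
$$\{h_t,p_t\}=-\dot p_t,\qquad\{h_t,q_t\}=-\dot q_t$$
are then compatible. The solution vanishing on $p_t=q_t=0$ generates the required isotopy, and this isotopy fixes the point.

Hence $\mathcal E$ is canonical on $Y\setminus\Sigma$. Property (E1) follows by pulling back a splitting, or by replacing $p$ with $p/\lambda$. Property (E2) follows from Lemma 3.

Note that $\tau\mapsto X(\tau)^+$ identifies $\mathcal E/\mathcal O$ with the torsor of holomorphic primitives of $Q^+$. The latter is given by the cocycle $g_{\alpha\beta}$. In particular, only finitely many monomials in the jets of $\Gamma$ are needed in the transition functions of $\mathcal E$.

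### 3.2. Magnification and the obstruction in codimension two

Take a chart $x$ on $Y$, weights $w_i\in\{1,2\}$, a generically submersive map $\pi\colon S'\to Y$, and a function $\rho\not\equiv0$ on $S'$. For small $y\in\mathbb C^m$ put
$$\mu(\sigma,y)=\pi(\sigma)+\bigl(\rho(\sigma)^{w_i}y^i\bigr)_i,\qquad\sigma\in S',$$
where the addition is along the fibre. Pulling back by $\mu$ gives
$$\tilde P^{ij}=\rho^{-w_i-w_j}P^{ij}\circ\mu,\qquad\tilde\Gamma^k_{ij}=\rho^{w_i+w_j-w_k}\Gamma^k_{ij}\circ\mu,\qquad X^i\circ\mu=\rho^{w_i}\tilde X^i.\tag{4}$$
We call this the *magnified family* over $S'$. Where $\rho\ne0$, the map $\mu$ is a morphism.

Since $w_i\in\{1,2\}$, the connection $\tilde\Gamma$ has no poles. Suppose that $\tilde P$ has none either, and that we have an extension for it near $y=0$. Restricting its sections to $y=0$ and substituting $\tilde\Gamma$, we get an extension of $\pi^*\mathcal T$ to a $\pi^*\mathcal A$-torsor on $S'$. By (4), $X$ is holomorphic on it.

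We shall use two standard facts. Locally on $Y$, any nonzero coherent ideal becomes locally generated by a monomial after finitely many blow-ups with smooth centres over its zero set [BM]. For such a composite $\pi$ we have $\pi_*\mathcal O=\mathcal O$ and $R^1\pi_*\mathcal O=0$. Consequently,
$$\text{every }\pi^*\mathcal A\text{-torsor is the pull-back of an }\mathcal A\text{-torsor on }Y.\tag{5}$$

Now suppose that near some point $\Sigma$ is a submanifold $Z=\{s=t=0\}$ of codimension two. The torsor $\mathcal E$ has sections on $\{s\ne0\}$ and on $\{t\ne0\}$. The obstruction to prolonging it across $Z$ is the doubly polar part of their difference,
$$\theta=\sum_{i,j\ge1}\theta_{ij}\,s^{-i}t^{-j}\in\mathcal H^2_Z(\mathcal A).$$
Its coefficients are holomorphic along $Z$. Applying $X$ to the two sections shows that $\partial_P\theta=0$.

**Lemma 8.** *The sum $\theta$ is finite.*

*Proof.* Let $\pi$ be a composite of blow-ups after which $\mathcal I=(\rho)$ locally, and take all $w_i=1$. Then $\rho\tilde P=\rho^{-1}P\circ\mu$ is holomorphic and does not vanish at $y=0$. By §3.1 and (T2), the torsor $\pi^*\mathcal E$ extends across $\rho=0$ once its transition functions are multiplied by $\rho^{d-2}$. By (5), $g^{d-2}\theta=0$ for every $g\in\mathcal I$. The ideal $\mathcal I$ contains powers of $s$ and $t$. ∎

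Next we show that $\theta$ does not depend on the connection when $P$ has a nonzero linear part. The idea is that otherwise the flow $Q$ itself would simplify the singularity.

**Lemma 9.** *Let $B$ be a regular local ring of dimension two with commuting derivations $\partial_1,\dots,\partial_m$, and let $R_m[x]\to B$ be a homomorphism of differential $\mathbb C$-algebras. Assume that the entries of $P$ generate an ideal $I$ of finite colength and that some $\partial_iP^\alpha$ is a unit. Then $g_{\alpha\beta}$ is a coboundary on $\operatorname{Spec}B\setminus V(I)$.*

*Proof.* We use induction on the colength $k$, the case $k=0$ being clear. Let $k\ge1$, and let $\mathfrak m$ be the maximal ideal.

The entry $a=P^\alpha$ is not in $\mathfrak m^2$. So $B/(a)$ is a discrete valuation ring, and $I=(a,b)$ for another entry $b$. Write $P=aP_1+bP_2$. Since $I$ is not principal, $P_1$ and $P_2$ are independent modulo $\mathfrak m$.

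*Step 1: a linear form.* Work over the algebraic closure of $B/\mathfrak m$. Two linear maps with everywhere dependent values are proportional or have rank at most one. Skew maps have even rank, so $P_1\xi\wedge P_2\xi\ne0$ for general $\xi$.

This bi-vector annihilates $\xi$. The kernels of the nonzero members of the pencil $\langle P_1,P_2\rangle$ have codimension at least two, so their union misses a general $\xi$. Hence $P_1\xi\wedge P_2\xi$ does not lie in the pencil. We can thus choose a $B$-linear form $\ell$ on bi-vectors with
$$\ell P_1=\ell P_2=0,\qquad\ell(P_1\xi\wedge P_2\xi)\not\equiv0\pmod{\mathfrak m}.$$
The last polynomial has a unit coefficient. It is therefore a non-zero-divisor on $E[\xi]$ for every $B$-module $E$.

*Step 2: the symbol of $Q$.* Suppose that the class of $g_{ab}$ in $H^2_{\mathfrak m}(B)\{\Gamma\}^+$ is nonzero. Pass to a degree in $\Gamma$ where it is nonzero, and let $r$ be its order and $\sigma$ its symbol.

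The class is closed, so $(aP_1\xi+bP_2\xi)\sigma=0$. Wedging with $P_2\xi$ and with $P_1\xi$, we get $a\sigma=b\sigma=0$. Hence $\sigma=\chi/(ab)$, where $\chi$ has coefficients in $B$ and $\chi\not\equiv0\pmod I$.

After changing $W_a$ and $W_b$ by Hamiltonian fields, we may assume that $g_{ab}$ itself has order $r$ and symbol $\chi/(ab)$. Then $W_a-W_b$ has order $r+1$ and symbol $\chi\,(P_1\xi/b+P_2\xi/a)$. Since $B[1/a]\cap B[1/b]=B$, there is a field $W'$ with coefficients in $B\{\Gamma\}$ such that $W_a-W'$ has order $r+1$ and symbol $\chi P_2\xi/a$. It follows that, in the chosen degree in $\Gamma$,
$$Q^+-\partial_PW'\quad\text{has order }r+2\text{ and symbol }\chi\,P_1\xi\wedge P_2\xi.$$
On the other hand, $L_{W'}P\equiv W'(a)P_1+W'(b)P_2$ modulo $I$, so $\ell(\partial_PW')\equiv0$. By Step 1, $\ell Q\not\equiv0\pmod I$.

The jets of a connection polynomial in $x$ are related to its coefficients by an invertible triangular substitution. So there is a connection $\Gamma'$ with entries in $\mathbb C[x]$ such that
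$$\ell Q(P,\Gamma')\notin I.\tag{6}$$

*Step 3: deformation by the flow.* Let $\delta$ be the derivation which commutes with the $\partial_i$, kills $x$, and sends $P$ to $Q(P,\Gamma')$. At regular points $Q$ is a Lie derivative of $P$, so $\delta$ is well defined on $R_m[x]$ by Remark 1. Then $\exp(\varepsilon\delta)$ gives a differential homomorphism $R_m[x]\to B[[\varepsilon]]$. Denote the images of $P,a,b$ by $P_\varepsilon,a_\varepsilon,b_\varepsilon$.

The ring $C=B[[\varepsilon]]/(a_\varepsilon,b_\varepsilon)$ is Cohen–Macaulay of dimension one, $\varepsilon$ is a non-zero-divisor in it, and $C/\varepsilon C$ has length $k$. Hence the lengths of $C_{\mathfrak q}$ at the minimal primes $\mathfrak q$ add up to at most $k$.

By (6), the element $\ell P_\varepsilon=\varepsilon\,\ell Q(P,\Gamma')+\cdots$ is nonzero in $C$, and therefore in some $C_{\mathfrak q}$. So the entries of $P_\varepsilon$ generate an ideal of colength less than $k$ in every $B[[\varepsilon]]_{\mathfrak q}$.

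By induction, the cocycle is trivial at each $\mathfrak q$. Its torsor thus extends to the punctured spectrum of $B[[\varepsilon]]$. This ring is regular of dimension three, so the torsor is trivial. Setting $\varepsilon=0$ contradicts the assumption of Step 2. ∎

### 3.3. Mild zeros

**Definition 3.** A zero of $P$ is *mild* if there is a chart $(s,z^2,\dots,z^m)$ with $s\in\mathcal I$ in which one of the derivatives
$$\partial_z\{z',z''\},\qquad\partial_z\{s,z'\},\qquad\partial_z\partial_{z'}\{s,z''\},\qquad\partial_s\{s,z\}\tag{7}$$
is nonzero at that point. Here $z,z',z''$ range over the $z^i$.

Mildness is an open condition on $\Sigma$.

**Proposition 10.** *Near a mild zero, $\mathcal E$ has a unique prolongation to an extension. It satisfies* (E1) *and* (E2).

*Proof.* We prove existence together with the following assertion:

> (U) A section $f$ of $\mathcal A$ off $\Sigma$ with holomorphic $\partial_Pf$ is holomorphic.

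Assertion (U) gives uniqueness, and hence (E1). It also gives (E2), when applied to the unique $g\in\mathcal A^+$ off $\Sigma$ with $\partial_Pg=X(\tau)^+-W_*$.

*Case I: $\Sigma=\{s=0\}$.* Only the last derivative in (7) can be nonzero. So $H_s/s$ is holomorphic and does not vanish, and we can choose $z$ with $\{s,z\}=s$. The fields $H_s/s$ and $H_z/s$ commute and are independent. The bracket of two of their common first integrals is again a first integral. It vanishes on $s=0$, hence everywhere. Thus $P=s\,\partial_s\wedge\partial_z$ in a chart $(s,z,c)$.

The Lie derivative along $H_z=-s\partial_s$ is homotopic to zero on the Poisson complex. On a polar part of order $i\ge1$ in $s$, it multiplies the leading coefficients by $i$ or $i+1$. So it is invertible on finite polar parts, and the complex of these is acyclic.

The Darboux coordinates $(\log s,z,c)$ define a single-valued flat connection $D$ off $\Sigma$. The field $X_D$ has a pole of finite order, and its polar part is closed. By acyclicity, $X(\tau_D+f)$ is holomorphic for some $f$. This proves existence.

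For (U), the total derivative $s\,\partial_sf$ is holomorphic. This settles the part of $f$ independent of $\Gamma$. For $f^+$, descending induction on the order shows that all coefficients have poles of finite order. By acyclicity they have none.

*Case II: $\Sigma$ has codimension at least two.* Here (U) is Hartogs' theorem, which also shows that $X$ is holomorphic on any prolongation. Torsors under $\mathcal O$ extend across analytic sets of codimension at least three [S]. So it suffices to prove that $\theta=0$ at general points of each component $Z\subset\Sigma$ of codimension two.

At such a point $\mathcal I=(s,t^k)$ and $P=sP_1+t^kP_2$. We can take $t$ to be either a fibre coordinate or a function on $S$.

Suppose first that $P_1(ds)\ne0$, and that $k\ge2$ or $t$ is a function on $S$. Give $(s,t)$ the weights $(1,2)$ if $t$ is a function on $S$, and $(3,2)$ otherwise. Some Hamiltonian field then equals $\lambda s\partial_s$, with $\lambda$ a unit on $Z$, plus terms of positive weight. It multiplies the lowest-weight terms $\theta_{ij}s^{-i}t^{-j}$ of the finite sum $\theta$ by $-i\lambda$. Since it kills $\theta$, we get $\theta=0$.

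In the remaining cases, (7) shows that $t$ is a fibre coordinate and that
$$k=1,\qquad\text{or}\qquad k=2,\quad P_1(ds)|_Z=0,\quad P_2(ds)|_Z\ne0.\tag{8}$$
Apply Lemma 9 to a local ring of $Y$ localized at $(s,t)$. It gives $\theta^+=0$. So $\theta$ is independent of the connection, and we may compute it with the trivial connection of any chart.

Suppose that $\theta\ne0$. Choose a general point of $Z$ at which the terms of highest total pole order do not all vanish; this condition is independent of the chart. Lemma 11 in Appendix A provides a chart centred there, integer weights $w_i\ge0$ with $w_s,w_t>0$, and $\omega\ge0$, with the following property. For $\mu_\varepsilon(x)=(\varepsilon^{w_i}x^i)$, the bi-vectors
$$P_\varepsilon=\varepsilon^{-\omega}\mu_\varepsilon^*P$$
form a holomorphic family whose zero set, near the centre and $\varepsilon=0$, is $Z\times\mathbb C$.

By §3.1 this family has an obstruction class, holomorphic in $\varepsilon$. The map $\mu_\varepsilon$ preserves $\nabla_0$. So by (E1), the coefficients of that class at $\nabla_0$ are, for $\varepsilon\ne0$,
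$$\varepsilon^{-\omega(d-2)-iw_s-jw_t}\;\theta_{ij}\circ\mu_\varepsilon.$$
All these exponents are negative. Hence every $\theta_{ij}$ vanishes at the centre, a contradiction. ∎

### 3.4. The remaining zeros

*End of the proof of Theorem 7.* We apply the following construction twice.

- The first pass treats the zeros where $P$ has a nonzero first derivative. We use a chart $(s,z)$ with $s\in\mathcal I$, and the weights $w_s=2$, $w_z=1$.
- The second pass treats all other zeros. We use any chart, with all weights equal to $1$.

To a derivative $\partial_IP^{ij}$ attach the number $e=w_i+w_j-w(I)\le3$, where $w(I)$ is the sum of the weights of the differentiations. Let $\mathfrak a$ be the ideal generated by the powers $(\partial_IP^{ij})^{6/e}$ with $e>0$.

Blow up until $\mathfrak a$ is locally generated by a monomial, and then locally extract sixth roots of the variables in that monomial. This gives maps $\pi\colon S'\to Y$ with $\mathfrak a\mathcal O_{S'}=(\rho^6)$.

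The Taylor coefficients of $\tilde P$ at $y=0$ are, up to factorials, $\rho^{-e}\partial_IP^{ij}\circ\pi$. So $\tilde P$ is holomorphic, and at each point of $\{y=0\}$ some coefficient with $e>0$ is nonzero.

In the first pass, this means that $\tilde P$ is nonzero or has a mild zero. Indeed, (7) lists exactly the derivatives of positive order with $e>0$, and $\rho^{-2}s\circ\mu$ is a coordinate lying in the ideal of $\tilde P$. In the second pass, it means that the $1$-jet of $\tilde P$ is nonzero. In either pass, the extension for the magnified family has already been constructed.

By §3.2 we obtain an extension of $\pi^*\mathcal T$ over $S'$. By (E1), it is compatible with further changes of base and is unchanged when $\rho$ is multiplied by a unit. In particular, it is invariant under the finite group of the root covering. Averaging its sections gives an extension on the blow-up of $Y$. By (5), this descends to an extension $\mathcal E$ on $Y$.

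Any two choices of $S'$ are dominated by a third, and a function whose pull-backs are holomorphic is locally bounded, hence holomorphic. So $\mathcal E$ does not depend on $S'$.

Nor does it depend on the chart. For another chart $x'$ of the same kind, consider the functions
$$y'^i=\rho^{-w_i}\bigl(x'^i\circ\mu-x'^i\circ\pi\bigr).$$
They are holomorphic. This is clear for $w_i=1$. For $s'\in\mathcal I$ it holds because all entries of $P\circ\mu$ are divisible by $\rho^2$. The Jacobian determinant of $y\mapsto y'$ equals that of $x\mapsto x'$, so this map is invertible. Therefore magnification by $\rho$ in the second chart is holomorphic, which means that $\rho$ divides the corresponding function $\rho'$. By symmetry they differ by a unit. The two magnified families are thus isomorphic, and they give the same $\mathcal E$.

At points treated earlier, $\mathfrak a=(1)$ in a suitable chart. There $\mu$ is a morphism, so we recover the previous extension. The construction commutes with morphisms and rescalings, which gives (E1).

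Finally, let $m\le n-2$ and $\tau\in\mathcal E$. Define $g\in j_*\mathcal A^+$ by $\partial_Pg=X(\tau)^+-W_*$. The field $W_*$ commutes with $\mu$, being equivariant under diagonal matrices. So (E2) for the magnified family shows that $\pi^*g$ is holomorphic. Hence $g$ is holomorphic, which is (E2). ∎

## 4. From flows to star-products

*Proof of Theorem 1.* By §2.1 it remains to treat a homogeneous flow of degree $d\ge3$. Apply Theorem 7 to $M$ over a point and evaluate at $\nabla$. This gives an $\mathcal O_M$-torsor, and any global section $\tau$ of it satisfies $Q=\partial_PX(\tau)$.

If $M$ is Stein, such a section exists. If $M$ is real-analytic, then $P$ and $\nabla$ extend to a Stein complexification [Gr]. We solve the equation there and take the real part on $M$.

Let $M$ be affine algebraic. Choose a smooth projective compactification $\bar M$ with boundary divisor $\Delta$, locally given by $u=0$. Magnify over the base $\bar M$, with all $w_i=1$ and $\rho=u^N$. For large $N$ the function $(u\circ\mu)/u$ is a unit near $y=0$, and $\tilde\Gamma$ is holomorphic. So is $u^l\tilde P$ for some $l$.

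Apply Theorem 7 to $u^l\tilde P$. By (E1), our torsor extends to a torsor under $\mathcal O_{\bar M}\bigl(l(d-2)\Delta\bigr)$, on which $X$ has poles of bounded order. By GAGA this torsor is algebraic, so it has an algebraic section over the affine variety $M$. The corresponding field $X$ is meromorphic on $\bar M$, hence algebraic. ∎

*Proof of Theorem 2.* Let $\mathcal G(P)$ be the set of formal Poisson structures $\exp(L_Z)P$ with $Z=O(\hbar)$. Let $Q$ be a universal flow without linear part, let $i\ge1$, and let $\nu\in1+\hbar\,\mathbb C[[\hbar]]$. We first show that the equation
$$\dot\Pi=\hbar^iQ(\Pi,\nabla)\tag{9}$$
preserves $\nu\,\mathcal G(P)$.

Let $\nabla'=\nabla+O(\hbar)$ be a formal connection. By polynomial interpolation, each coefficient of $Q(\nu P,\nabla')$ is a linear combination of values of the homogeneous parts of $Q$ at $P$ and ordinary connections. It is a coboundary by Theorem 1. Fixing a linear right inverse of $\partial_P$ on coboundaries, we can write
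$$\hbar^iQ(\nu P,\nabla')=L_{Z(\nabla')}(\nu P),$$
where $Z(\nabla')=O(\hbar)$ depends polynomially on $\nabla'$. The equation $\dot\varphi_t=Z(\varphi_{t*}\nabla)\circ\varphi_t$ for a formal diffeomorphism can be solved order by order in $\hbar$, with any initial value. Then $\Pi_t=\varphi_t^*(\nu P)$ solves (9), as required.

Now suppose that, after a universal equivalence, $\star$ agrees with $\star^K_\Pi$ modulo $\hbar^k$. Here $\Pi=P+O(\hbar)$ is a series of universal bi-vectors, and $\Pi\in\nu\,\mathcal G(P)$ on every admissible manifold, with $\nu$ independent of the manifold. For $k=1$ this holds with $\Pi=P$.

The difference of the two products at order $k$ is a universal Hochschild cocycle. It is the sum of a universal bi-vector $\frac12Q$ and the coboundary of a universal operator. Indeed, in terms of symmetrized covariant derivatives the Hochschild differential is algebraic, and the Hochschild–Kostant–Rosenberg splitting can be chosen $GL_n$-equivariant (cf. [ACG, §3]). Remove the coboundary by an equivalence $1+O(\hbar^k)$.

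For $k=1$ we have $Q=0$. For $k\ge2$, the totally skew part of the associativity equation at order $k+1$ says that $\partial_PQ=0$. So $Q=\kappa P+Q'$, where $Q'$ is a universal flow without linear part.

Let $\Pi$ evolve for unit time by (9), with $Q'$ and $i=k-1$, and multiply the result by $1+\kappa\hbar^{k-1}$. The new series is universal, and it lies in $(1+\kappa\hbar^{k-1})\,\nu\,\mathcal G(P)$. Its Kontsevich product agrees with $\star$ modulo $\hbar^{k+1}$.

The process converges $\hbar$-adically, and so do the formal diffeomorphisms. Thus $\star$ is equivalent to $\star^K_\Pi$ with $\Pi\in\nu\,\mathcal G(P)$, and hence to $\star^K_{\nu P}$. The uniqueness of $\nu$ is proved in Appendix B. ∎

## Discussion

### Graph flows

By Jost's globalization [J], the flow of a degree zero cocycle in the graph complex extends from affine manifolds to a universal flow. So Theorem 1 applies to these flows, the tetrahedral one included. This agrees with the non-triviality statement in [BBK], because our field $X$ depends on a section of a torsor and is not claimed to be universal. For the same reason, the equivalence in Theorem 2 is constructed on each manifold separately.

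### Open problems

**Open problem 1.** Do Theorems 1 and 2 hold for all $C^\infty$ Poisson structures? Our proof uses holomorphic extension theorems and does not cover this case.

**Open problem 2.** Do they hold for formulae which are defined only for flat connections? Lemma 3 requires the connection to be a free field.

## Appendix A. Weights at a zero set of codimension two

**Lemma 11.** *Let $\mathcal I=(s,t^k)$, where $s,t$ are fibre coordinates, and assume* (8). *At a general point of $Z$ one can complete $s,t$ to a centred chart, and choose integer weights $w_i\ge0$ with $w_s,w_t>0$, so that the lowest-weight part of $P$ has weight $\omega\ge0$ and vanishes only on $Z$ near that point.*

Here $x^I\partial_i\wedge\partial_j$ has weight $w(I)-w_i-w_j$, and functions on $S$ have weight zero.

*Proof.* Put $J=(s,t)$, and let $z,z'$ denote the remaining coordinates.

**The case $k=1$.** Let $\mathfrak g$ be the Lie algebra given by the linear part of $P$ at a point of $Z$. Its derived algebra is $\mathfrak n=\langle ds,dt\rangle$. So $\mathfrak g$ is solvable, and $\mathfrak n$ is nilpotent of dimension two, hence abelian. Thus $\{s,t\}\in J^2$. We may assume that $\dim[\mathfrak g,\mathfrak n]$ is constant along $Z$. In all three subcases we shall have $\omega=0$.

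(a) Let $[\mathfrak g,\mathfrak n]=0$, so that $\{s,z\},\{t,z\}\in J^2$. Take $w_s=w_t=2$ and $w_z=1$. The part of weight zero contains the linear terms of the brackets $\{z,z'\}$, which span $\mathfrak n$.

(b) Let $[\mathfrak g,\mathfrak n]=\mathfrak n$. Take $w_s=w_t=1$ and $w_z=0$. The part of weight zero contains the linear terms of $\{z,s\}$ and $\{z,t\}$, which span $\mathfrak n$.

(c) Let $[\mathfrak g,\mathfrak n]$ be a line. Commuting endomorphisms of a plane with images in a fixed line are proportional. So the centralizer $\mathfrak c$ of $\mathfrak n$ is a hyperplane in $\mathfrak g$ containing $\mathfrak n$. Hence $\mathfrak c/\mathfrak n$ is the annihilator of a line field along the fibres of $Z$.

The nonzero skew form $\mathfrak g\times\mathfrak g\to\mathfrak n/[\mathfrak g,\mathfrak n]$ has a kernel of codimension at least two. We can therefore choose a coordinate $v$ whose restriction to $Z$ is a first integral of the line field, with $dv$ outside this kernel. Then $\{v,s\},\{v,t\}\in J^2$.

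Take $w_s=w_t=w_v=1$ and $w_z=0$ for the other coordinates. The part of weight zero contains the linear terms of $\{z,s\}$, $\{z,t\}$ and $\{z,v\}$, which span $\mathfrak n$.

**The case $k=2$.** All brackets lie in $(s,t^2)$, and those involving $s$ lie in $J^2$.

(d) Let $P_1(dt)=0$ on $Z$. Then all Hamiltonian fields raise the $J$-adic order, and some $\{z,z'\}$ is a unit multiple of $s$ modulo $J^2$. The Jacobi identity for $t,z,z'$ gives $\{s,t\}\in J^3$.

Take $w_s=4$, $w_t=3$, $w_z=2$. Then $\omega=0$. The part of weight zero has an entry proportional to $s$, coming from $\{z,z'\}$. Since $P_2(ds)\ne0$, it also has an entry proportional to $t^2$, coming from some $\{s,z\}$.

(e) Let $P_1(dt)\ne0$ on $Z$. Take $w_s=3$, $w_t=2$, $w_z=0$. All terms of $P$ have weight at least one, except possibly $\{s,t\}\,\partial_s\wedge\partial_t$. Each $H_z$ has weight at least one, and its part of weight one is
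$$V=\alpha s\,\partial_t+\beta t^2\partial_s,$$
with $\alpha,\beta$ independent of $s,t$. For some $z$ we have $\alpha\ne0$.

Suppose that $\{s,t\}$ has a lowest term $F$ of weight at most five. Then $F$ is a multiple of $t^2$ or of $st$. Since $V$ is divergence-free, the lowest part of the identity $L_{H_z}P=0$ reads $V(F)=0$. But $V(t^2)=2\alpha st$ and $V(st)=\alpha s^2+\beta t^3$ are nonzero.

So there is no such term, and $\omega=1$. The part of weight one has an entry $\alpha s$ with $\alpha\ne0$. Since $P_2(ds)\ne0$, it also has an entry $\beta t^2$ with $\beta\ne0$. ∎

## Appendix B. The condition $n\ge4$ is necessary

Put $\Lambda^j=\nabla_iP^{ij}$ and $G=\nabla_i\Lambda^j\,\nabla_j\Lambda^i$. Where $P$ and its first derivatives vanish, the scalar $G$ does not depend on $\nabla$. Its value there is thus invariant under diffeomorphisms, including formal ones.

Consider $P_\lambda=\lambda xy\,\partial_x\wedge\partial_y$ on $\mathbb C^n$, $n\ge2$, with the trivial connection. Then $G=2\lambda^2$. Hence distinct series $\lambda(\hbar)$ with the same nonzero constant term give inequivalent formal Poisson structures. By §1.2, this proves the uniqueness of $\nu$ in Theorem 2.

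For $n=2,3$, any function multiple of a Poisson bi-vector is Poisson. So $Q=GP$ is a universal flow, and $\star^K_{(1+\hbar^2G)P}$ is a universal star-product.

We have $Q(P_\lambda)=2\lambda^2P_\lambda$, and the invariant $G$ shows that $P_\lambda$ is not a coboundary for $\lambda\ne0$. So no constant $\kappa$ serves for all $\lambda$. Likewise, the star-product would require $\nu=1+2\lambda^2\hbar^2$ for every $\lambda\ne0$. Both theorems therefore fail in dimensions two and three.
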